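\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\w}{\omega}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\g}{\mathbf g}
\newcommand{\lrc}{\lrcorner\,}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{The Yang-Mills heat semigroup on four-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Yang-Mills heat equation has a unique solution for all time over every compact Riemannian manifold with smooth boundary of dimension $n\le 4$. The initial connection lies in the Sobolev class $W_1$, which is critical for $n=4$. Neither its energy nor the shape of the boundary is restricted. We treat Neumann and Marini boundary conditions, as well as the Dirichlet condition with an arbitrary smooth boundary connection. The main step is to show that in four dimensions energy cannot concentrate at a boundary point in finite time. This extends Waldron's theorem to manifolds with boundary. In three dimensions we also allow large data in the critical class $H_{1/2}$. The range of dimensions is optimal for each boundary condition.
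\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The critical dimension}

The Yang-Mills heat equation
\begin{equation}\label{ymh}
A'(t)=-d_{A(t)}^*B(t),\qquad A(0)=A_0,
\end{equation}
is the gradient flow of the energy $\frac12\|B\|_2^2$, where $B$ is the curvature of the connection $A$. In dimension $n$, shrinking a connection by a factor $\la$ multiplies its energy by $\la^{n-4}$. Thus the energy prevents concentration when $n\le3$, favors it when $n\ge5$, and is indifferent to it when $n=4$.

In the absence of a boundary the consequences are known. R{\aa}de \cite{Ra1} proved long time existence for $n\le3$. Naito \cite{Na} and Grotowski \cite{Gro} found solutions that blow up for $n\ge5$. For $n=4$, Struwe \cite{St} and Kozono, Maeda and Naito \cite{KMN} constructed weak solutions which might develop point singularities. Waldron \cite{Wa} proved that such singularities do not form in finite time, as had been conjectured in \cite{SST}. Chan and Hong \cite{CH} have recently shown that Struwe's solutions are unique. For the theory over $\R^4$ see \cite{OT}.

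\subsection{Manifolds with boundary}

Charalambous and Gross \cite{CG} proved long time existence and uniqueness over compact three-manifolds with boundary. They took $A_0\in W_1$ for homogeneous Dirichlet and Neumann conditions, and $A_0\in C^2$ for the gauge invariant condition of Marini \cite{Ma}. Gross \cite{Gr} reached the critical class $H_{1/2}$ over $\R^3$ and over convex domains in $\R^3$. These works and their sequels are surveyed in \cite{Ch}. In four dimensions, Pulemotov \cite{Pu} bounded the curvature when the boundary is convex and the initial energy is small. We know of no earlier result for large energy and a general boundary.

We will prove the theorems of \cite{CG} in all dimensions $n\le4$, for all $W_1$ data and any bundle, with inhomogeneous Dirichlet data allowed.

The four dimensional case does not follow from \cite{Wa} by doubling. For the Dirichlet condition the required odd reflection is not a symmetry of the nonabelian equation. For the other conditions the doubled metric is in general only Lipschitz. This matters because Waldron's argument follows a quantity of size $\la^2$, where $\la$ is the scale of concentration, while a Lipschitz metric produces errors of size $\la$.

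\subsection{Technical description and history}

The overall strategy is Waldron's \cite[Section 2]{Wa}. One follows the second moment $\int r^2|B|^2$, cut off near $r=\sqrt\la$. In the neck outside the scale $\la$ one proves that $B$ and $A'$ decay like $r^{-4}$ and $r^{-3}$. One concludes that reducing $\la$ by a fixed factor has a cost of order $1/|\log\la|$, and these costs have a divergent sum. For stationary solutions the decay of $B$ goes back to Uhlenbeck \cite{Uh} and R{\aa}de \cite{Ra2}.

Two new ingredients take this strategy to the boundary. The first is the choice of weight. The boundary term in the moment identity is, up to terms involving the prescribed data, the energy density times the normal derivative of the weight. We add to the squared distance a small multiple of a normal coordinate. This gives the boundary term a favorable sign on any boundary, while keeping the Hessian of the weight a multiple of the metric up to admissible errors.

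The second is a proof of the decay of $A'$ by a weighted energy inequality, in place of the radial comparison arguments of \cite{Wa}. It rests on Lemma \ref{hardy}, an inequality for divergence free forms in the spirit of \cite{CM}. Only first derivatives of the metric enter, and so the proof works unchanged on a half neck. The argument covers interior points too, and we do not need to quote the results of \cite{Wa}.

For short time existence we use the gauge fixing of Zwanziger, Donaldson and Sadun, as in \cite{CG}, together with the iteration of Fujita and Kato \cite{FK}. The bound on $\int\|A'\|_4\,dt$ that keeps the solution in $W_1$ in \cite{CG} is not available at the critical index. We replace it by a bound on the $L^4$ norm of $\int|A'|\,dt$. Uniqueness rests on an identity from \cite{CG}.

\section{Statement of results}

\begin{notation}
$M$ is a compact Riemannian manifold of dimension $n\ge2$, with metric $\g$, smooth boundary and outward unit normal $\nu$. We fix a vector bundle over $M$ whose structure group $K$ is a compact group of orthogonal matrices, and a smooth connection $\bar A$ with curvature $\bar B$. Forms take values in the adjoint bundle, which carries an invariant inner product. $W_k$ is the space of sections with $k$ derivatives in $L^2$, and $A\in W_1$ means $A-\bar A\in W_1$. A gauge function $g$ acts by $A^g=A+g^{-1}d_Ag$. The adjoint of $[v\wedge\cdot\,]$ is written $[v\lrc\cdot\,]$. The tangential and normal parts of a form on $\p M$ are $\w_{tan}$ and $\w_{norm}$. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $M$, the bundle and $\bar A$.
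\end{notation}

\begin{definition}\label{strong}
Let $n\le4$. A \emph{strong solution} on $[0,T)$ is a continuous map $A:[0,T)\to W_1$ such that
\begin{itemize}
\item[a)] for $0<t<T$, $B(t)\in W_1$, and the $L^2$ derivative $A'(t)$ exists and equals $-d_{A(t)}^*B(t)$;
\item[b)] $\|B(t)\|_\infty$ is locally bounded on $(0,T)$, and $t\|B(t)\|_\infty\to0$ as $t\downarrow0$.
\end{itemize}
\end{definition}

\subsection{Dirichlet, Neumann and Marini boundary conditions}

We impose, for $t>0$, one of the conditions
\[
\text{(M)}\quad B(t)_{norm}=0,\qquad\qquad \text{(D)}\quad (A(t)-\bar A)_{tan}=0 .
\]
In case (D) the connection $\bar A$ is arbitrary. In case (M) it is only a reference, and we choose it with $\bar B_{norm}=0$, for example as a product near $\p M$. A \emph{smooth solution} is a solution of the differential equation \eqref{ymh} that is $C^\infty$ up to $\p M$ and satisfies (M) or (D).

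\begin{theorem}[Marini and Neumann boundary conditions]\label{thmM}
Let $n\le4$ and $A_0\in W_1$. There is exactly one strong solution on $[0,\infty)$ with $A(0)=A_0$ that satisfies {\rm(M)}. Moreover $(A(t)-A_0)_{norm}=0$ for all $t$.
\end{theorem}

\begin{theorem}[Dirichlet boundary conditions]\label{thmD}
Let $n\le4$, $A_0\in W_1$ and $(A_0-\bar A)_{tan}=0$. There is exactly one strong solution on $[0,\infty)$ with $A(0)=A_0$ that satisfies {\rm(D)}.
\end{theorem}

\begin{theorem}[Regularity]\label{thmR}
In both cases $A(t)=\tilde A(t)^k$ for $t>0$, where $\tilde A$ is a smooth solution on $(0,\infty)$ and $k\in W_2$ is a gauge function independent of $t$. Furthermore $t^{n/4}\|B(t)\|_\infty\to0$ as $t\downarrow0$.
\end{theorem}

\begin{remark}
Take $n=3$, a product bundle and $\bar A=0$. We then recover the three main theorems of \cite{CG}, without the $C^2$ hypothesis in the Marini case. The Neumann problem is the case $(A_0)_{norm}=0$ of Theorem \ref{thmM}. As in \cite{CG}, uniqueness is asserted among solutions with curvature bounds, here those in b). We make no assertion about $t\to\infty$, where concentration can occur \cite{SST}.
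\end{remark}

The heart of the paper is the following apriori statement. It is proven in Section \ref{secB}.

\begin{theorem}\label{thmB}
Let $n\le4$ and $T<\infty$. The curvature of a smooth solution on $[0,T)$ is bounded on $[0,T)\times M$.
\end{theorem}

\subsection{Critical data in three dimensions, and higher dimensions}

Let $H_1$ be the space of 1-forms in $W_1$ with $\w_{norm}=0$ in case (M), or $\w_{tan}=0$ in case (D). Let $H_{1/2}$ be the interpolation space $(L^2,H_1)_{1/2,2}$.

\begin{definition}
Let $n=3$. A \emph{solution of finite action} is a family $A(t)=\tilde A(t)^k$, $t>0$, where $\tilde A$ is a smooth solution with $\int_0^1t^{-1/2}\|\tilde B(t)\|_2^2\,dt<\infty$, and $k\in W^{1,3}$ is a gauge function, equal to $I$ on $\p M$ in case (D).
\end{definition}

\begin{theorem}\label{thmH}
Let $n=3$ and $A_0-\bar A\in H_{1/2}$. There is exactly one solution of finite action on $(0,\infty)$ such that $A(t)\to A_0$ in $L^2$ as $t\downarrow0$. The map $t\mapsto A(t)-\bar A$ is continuous from $[0,\infty)$ into $H_{1/2}$.
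\end{theorem}

In \cite{Gr} the manifold is $\R^3$ or a convex domain in it. There, at least in the arXiv version, finite action and continuity in $H_{1/2}$ are obtained for small data.

\begin{theorem}\label{thm5}
Let $M$ be the unit ball in $\R^n$, $n\ge5$, with the product $SO(n)$ bundle and $\bar A=0$. Under either {\rm(M)} or {\rm(D)} there is a smooth solution with $A_{norm}=0$ whose curvature blows up in finite time.
\end{theorem}

All of these theorems except Theorem \ref{thmB} are proven in Section \ref{secL}.

\section{Identities and local estimates for smooth solutions}

\subsection{Pointwise and integral identities}

For a smooth solution write $u=A'$ and $e=\frac12|B|^2$. In an orthonormal frame the stress tensor is $S_{ij}=\sum_k\langle B_{ik},B_{jk}\rangle-e\,\delta_{ij}$. Its trace is $(4-n)e$.

\begin{lemma}
We have
\begin{equation}\label{pt}
B'=d_Au,\qquad d_A^*u=0,\qquad u'=-d_A^*d_Au-[u\lrc B].
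\end{equation}
In case {\rm(M)}, $u_{norm}=0$ and $(d_Au)_{norm}=0$. In case {\rm(D)}, $u_{tan}=0$. If $\phi$ is smooth and $\psi$ is Lipschitz on $M$, then
\begin{align}
\frac d{dt}\int_M\phi e+\int_M\phi|u|^2&=-(d\phi\wedge u,B)=\int_M\langle S,\n^2\phi\rangle-\int_{\p M}S(\nu,\n\phi),\label{mom}\\
\frac12\frac d{dt}\|\psi u\|_2^2&=-\|d_A(\psi u)\|_2^2+\|d\psi\wedge u\|_2^2-([\psi u\wedge\psi u],B).\label{wen}
\end{align}
\end{lemma}

\begin{proof}
The identities \eqref{pt} follow by differentiation and from $(d_A^*)^2B=[B\lrc B]=0$. In case (M) the form $*B$ has zero tangential part, hence so does $d_A{*B}$, and therefore $u_{norm}=0$. The other boundary conditions are the time derivatives of (M) and (D).

We may thus integrate by parts without boundary terms in $(d_A(\phi u),B)$ and in $(d_A^*d_Au,\psi^2u)$. This gives the first equality in \eqref{mom}, and \eqref{wen}. The Bianchi identity gives $\sum_i\n_iS_{ij}=\sum_k\langle u_k,B_{jk}\rangle$. The divergence theorem then gives the second equality in \eqref{mom}.
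\end{proof}

With $\phi=1$ we get $\frac d{dt}\|B\|_2^2=-2\|u\|_2^2$. Next take $\phi=\chi^2$, where $0\le\chi\le1$ and $|d\chi|\le C/\rho$. Integrating \eqref{mom} and applying the Schwarz inequality, we find for any two times $t,t'$ in an interval $I$ that
\begin{equation}\label{slow}
\|\chi B(t')\|_2\le C\|\chi B(t)\|_2+C\big(1+|I|^{1/2}\rho^{-1}\big)\|u\|_{L^2(I\times\operatorname{supp}\chi)} .
\end{equation}

\subsection{Small energy estimates}

Let $U_\rho(x)$ be the closed metric ball in $M$, and let $Q_\rho(x,t)=[t-\rho^2,t]\times U_\rho(x)$.

\begin{lemma}\label{epsreg}
Let $n\le4$. There are $\ep_0,\rho_0>0$ with the following property. Let $\rho\le\rho_0$, let $A$ be a smooth solution on $[t-\rho^2,t]$, and put $\mathsf e=\|B(t)\|_{L^2(U_\rho(x))}$ and $\mathsf d=\|u\|_{L^2(Q_\rho(x,t))}$. If either $|B|\le4\rho^{-2}$ on $Q_\rho(x,t)$, or $\rho^{2-n/2}(\mathsf e+\mathsf d)\le\ep_0$, then
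\begin{equation}\label{eps}
\rho^{1+n/2}|u(t,x)|\le C\mathsf d,\qquad \rho^{n/2}|B(t,x)|\le C(\mathsf e+\mathsf d+\rho^{n/2}).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $|B|\le4\rho^{-2}$. By \eqref{pt} and the Weitzenb\"ock formula, $(\p_t-\Delta_M)|u|^2\le C\rho^{-2}|u|^2$. On $\p M$ we have $|\p_\nu|u|^2|\le C|u|^2$. Indeed, in case (M), $(\n^A_\nu u)(X)=(\n^A_Xu)(\nu)=-u(\n_X\nu)$ for tangent $X$. In case (D), $d_A^*u=0$ gives $(\n^A_\nu u)(\nu)=-(\dv_{\p M}\nu)\,u(\nu)$. After multiplication by a fixed positive function, $|u|^2$ is therefore a subsolution with nonpositive normal derivative. Moser's local maximum estimate \cite{Li} gives $|u(t)|\le C\rho^{-1-n/2}\mathsf d$ on $U_{\rho/2}(x)$.

Now fix $t$. Use a radial gauge on a ball or half ball around $x$ of radius comparable to $\rho$, so that $|A|\le C/\rho$ there. In case (D), $B_{tan}$ is the curvature of the prescribed boundary connection. It and its tangential covariant derivative are bounded. So it has an extension $B^\flat$ with $|B^\flat|+\rho|\n B^\flat|\le C$. In the other cases let $B^\flat=0$.

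The system $d+d^*$ is elliptic with either boundary condition $\w_{tan}=0$ or $\w_{norm}=0$ \cite{Sc}. Apply its local $W^{1,8}$ estimate, after rescaling, to $\w=B-B^\flat$, using $d_AB=0$ and $d_A^*B=-u$. Since $W^{1,8}\subset L^\infty$, we obtain the second bound in \eqref{eps}.

Suppose next that $\rho^{2-n/2}(\mathsf e+\mathsf d)\le\ep_0$. By \eqref{slow}, $\|B\|_{L^2(U_{\rho/2}(x))}\le C(\mathsf e+\mathsf d)$ throughout $[t-\rho^2,t]$. Choose $\varrho\in[0,\rho/2]$ to maximize $(\rho/2-\varrho)^2\sup_{Q_\varrho(x,t)}|B|$. Let this supremum be $\mu^{-2}$, attained at $(t_1,x_1)$. If the maximum is at least $4$, then $\mu\le(\rho/2-\varrho)/2$, and so $|B|\le4\mu^{-2}$ on $Q_\mu(x_1,t_1)$. The first case then gives $1\le C(\ep_0+\rho_0^2)$, which is false for small $\ep_0$ and $\rho_0$. Hence the maximum is less than $4$, and the first case applies on $Q_{\rho/4}(x,t)$.
\end{proof}

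\section{Two inequalities on a cylinder}

Let $\Sigma$ be the unit sphere $S^3$ or a closed hemisphere in it. We give $\R\times\Sigma$ the product metric $\hat\g=ds^2+d\theta^2$, and put $Z_i=[i,i+1]\times\Sigma$. A dot denotes $\p_s$.

In this section forms are real valued, of class $W_1$ and compactly supported. If $\Sigma$ is a hemisphere, we assume that either their tangential or their normal part vanishes on the boundary. Odd or even reflection then extends them to $W_1$ forms on $\R\times S^3$. So in the proofs we may take $\Sigma=S^3$.

We use two standard facts about $S^3$. The nonzero eigenvalues of the Laplacian on functions are at least $3$. On coclosed 1-forms the self-adjoint operator $\curl=*d$ has no spectrum in $(-2,2)$.

\begin{lemma}\label{green}
Let $\w$ be a 2-form and $\Gamma=|d\w|+|d^*\w|$. Then
\[
\|\w\|_{W_1(Z_i)}\le C\sum_ke^{-2|i-k|}\|\Gamma\|_{L^2(Z_k)} .
\]
\end{lemma}

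\begin{proof}
Write $\w=ds\wedge\alpha_1+*\alpha_2$, where the $\alpha_j(s)$ are 1-forms on $S^3$, and let $\alpha_\pm=\alpha_1\pm\alpha_2$. Then
\[
|\dot\alpha_\pm\mp\curl\alpha_\pm|+|\dv\alpha_\pm|\le C\Gamma .
\]
The exact part of $\alpha_\pm(s)$ is bounded in $L^2(S^3)$ by its divergence. For the coclosed part, integrate the differential equation from $+\infty$ or $-\infty$, according to the sign of the eigenvalue of $\curl$. Its $L^2(S^3)$ norm is at most $C\int e^{-2|s-s'|}\|\Gamma(s')\|_{L^2(S^3)}\,ds'$. This bounds $\|\w\|_{L^2(Z_i)}$. The interior estimate for $d+d^*$ bounds the derivatives.
\end{proof}

\begin{lemma}\label{hardy}
Let $m:\R\to(0,9/4]$ be measurable. Let $v=v_0\,ds+v_1$ be a 1-form, with $v_1$ tangent to $\Sigma$, and put $\vartheta=\dot v_0+mv_0+\dv_\Sigma v_1$. Then, with absolute constants,
\begin{equation}\label{har}
\int\big(|dv|^2-(2-m)^2|v_1|^2\big)\ge c\int m\big(|v|^2+|\n v|^2\big)-C\int\frac{\vartheta^2}m .
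\end{equation}
\end{lemma}

\begin{proof}
We have $|dv|^2=|\dot v_1-d_\Sigma v_0|^2+|d_\Sigma v_1|^2$. The Hodge and eigenfunction decompositions on $S^3$ split \eqref{har} into three orthogonal cases.

If $v_0=0$ and $v_1$ is coclosed, then $\int_\Sigma|d_\Sigma v_1|^2\ge4\int_\Sigma|v_1|^2$. The left side is thus at least $\int|\dot v_1|^2+\frac14m(4-m)|d_\Sigma v_1|^2$, which suffices.

If $v_1=0$ and $v_0$ depends only on $s$, the left side is zero. Multiplying $\dot v_0+mv_0=\vartheta$ by $v_0$ and integrating gives $\int mv_0^2\le\int\vartheta^2/m$. Then also $\int m\dot v_0^2\le C\int\vartheta^2/m$, which proves \eqref{har}.

Finally let $Y$ be a normalized eigenfunction with eigenvalue $\mu^2\ge3$, and let $v_0=\xi(s)Y$ and $v_1=\eta(s)\mu^{-1}d_\Sigma Y$. Then $\vartheta=\vartheta_Y Y$, where $\vartheta_Y=\dot\xi+m\xi-\mu\eta$. The left side is $\int(\dot\eta-\mu\xi)^2-(2-m)^2\eta^2\,ds$. Integrate the term $-2\mu\dot\eta\xi$ by parts and substitute for $\dot\xi$. The result is
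\[
\int\Big(\dot\eta^2+(\mu\xi-m\eta)^2+\big(2\mu^2-m^2-(2-m)^2\big)\eta^2+2\mu\eta\vartheta_Y\Big)ds .
\]
Since $m^2+(2-m)^2\le41/8\le\frac74\mu^2$, the integrand is at least
\[
\dot\eta^2+(\mu\xi-m\eta)^2+\tfrac18\mu^2\eta^2-8\vartheta_Y^2 .
\]
Using the equation for $\dot\xi$ once more, this is at least $c(\dot\xi^2+\dot\eta^2+\mu^2\xi^2+\mu^2\eta^2)-C\vartheta_Y^2$.
\end{proof}

\section{Apriori estimates in a neck}

In this section $n=4$ and $A$ is a smooth solution.

\begin{notation}
Fix $p\in M$. If $p$ is interior, let $x$ be normal coordinates at $p$. If $p\in\p M$, let $x^1,x^2,x^3$ be normal coordinates on $\p M$, extended along normal geodesics, and let $x^4$ be the distance to $\p M$. Put $r=|x|$, $s=\log r$ and $\theta=x/r$. This identifies a punctured neighborhood of $p$ with an end of $\R\times\Sigma$.

The metric $r^{-2}\g$ differs from $\hat\g$ by $O(r)$, together with its first derivatives. The two metrics have the same normal direction on $\p M$, and $\p_\nu r=0$ there. The $\hat\g$ norm of a $q$-form is comparable to $r^q$ times its $\g$ norm. Norms refer to $\g$ unless we say otherwise.

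For very negative integers $i$ let $r_i=e^i$, $Z_i^*=Z_{i-1}\cup Z_i\cup Z_{i+1}$, and
\begin{align*}
z_i(t)&=\sup_{Z_i}r^2|B(t)|,& f_i(t)&=\|B(t)\|_{L^2(Z_i)}+r_i^{1/2}\|B(t)\|_{L^2(Z_i\cap\p M)},\\
h_i(t)&=r_i\|u(t)\|_{L^2(Z_i)},& d_i(t)&=\|u\|_{L^2([t-r_i^2/4,\,t]\times Z_i^*)} .
\end{align*}
\end{notation}

Clearly $f_i\le Cz_i$. Conversely, Lemma \ref{epsreg} with $\rho=r_i/2$ shows that if $\|B(t)\|_{L^2(Z_i^*)}+d_i(t)\le\ep_0$, then at time $t$
\begin{equation}\label{ann}
z_i\le C\big(\|B\|_{L^2(Z_i^*)}+d_i+r_i^2\big),\qquad h_i\le Cd_i .
\end{equation}

\begin{lemma}\label{gauge}
Fix $t$, and suppose that $z_k$ is sufficiently small for $a\le k\le b$. Then there is a gauge on $Z_a\cup\dots\cup Z_b$ in which $|A|_{\hat\g}\le Cz_k$ on each $Z_k$.
\end{lemma}

\begin{proof}
If $\Sigma$ is a hemisphere, transport a frame along the line $\R\times\{\text{pole}\}$, and then along the meridians of each $\{s\}\times\Sigma$. The connection form at a point is an integral of the curvature along its meridian, which gives the bound.

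If $\Sigma=S^3$, do this on two overlapping caps. The transition function $g$ satisfies $|dg|\le Cz_k$. Hence $g(s,\theta)=g(s,\theta_0)\exp\xi(s,\theta)$ with $|\xi|+|d\xi|\le Cz_k$, where $\theta_0$ is a fixed point of the equator. Cutting off $\xi$ in latitude glues the two gauges.
\end{proof}

\subsection{The curvature}

Below, $\ep_1>0$ is a sufficiently small constant.

\begin{proposition}\label{propB}
Fix $t$ and $a<b$, and put $\zeta_k=z_k+r_k$. Assume that either
\[
\mu=\tfrac32\ \text{ and }\ \max_{a\le k\le b}\zeta_k\le\ep_1,\qquad\text{or}\qquad \mu=2\ \text{ and }\ \sum_{k=a}^b\zeta_k\le\ep_1 .
\]
Then for $a\le i\le b$,
\begin{equation}\label{Best}
f_i\le C\Big((r_a/r_i)^\mu z_a+(r_i/r_b)^\mu z_b+\sum_{k=a}^be^{-\mu|i-k|}(h_k+r_k^2)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Work on the cylinder, in the gauge of Lemma \ref{gauge}. In case (D) extend $B_{tan}$, as in Lemma \ref{epsreg}, to a form $B^\flat$ whose $W_1(Z_k,\hat\g)$ norm is at most $Cr_k^2$. Otherwise let $B^\flat=0$. Let $\psi(s)$ be a cutoff that is supported in $[a,b+1]$ and equals $1$ on $[a+1,b]$. Put $\w=\psi(B-B^\flat)$ and $w_k=\|\w\|_{W_1(Z_k,\hat\g)}$.

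In the metric $r^{-2}\g$ the equations are $d_AB=0$ and $d_A^*B=-r^2u$. The $L^2(Z_k,\hat\g)$ norm of $r^2u$ is comparable to $h_k$. Replacing $d_A$ by $d$ and $r^{-2}\g$ by $\hat\g$ costs at most $C\zeta_k(|\w|+|\n\w|)$ on $Z_k$. So Lemma \ref{green} gives
\[
w_i\le C\sum_{k=a}^be^{-2|i-k|}(\zeta_kw_k+F_k),\qquad F_k=h_k+r_k^2+z_a\delta_{ka}+z_b\delta_{kb}.
\]
Let $G_i=\sum_ke^{-\mu|i-k|}F_k$ and $\Lambda=\max_iw_i/G_i$. Since $G_k\le e^{\mu|i-k|}G_i$,
\[
\Lambda\le C+C\Lambda\max_i\sum_ke^{-(2-\mu)|i-k|}\zeta_k\le C+C\ep_1\Lambda
\]
under either hypothesis. Thus $\Lambda\le C$. For $a<i<b$ the trace inequality gives $f_i\le C(w_i+r_i^2)$. For $i=a,b$ use $f_i\le Cz_i$.
\end{proof}

\subsection{The time derivative}

\begin{proposition}\label{propu}
Let $a<i<b$, $\la=r_a$ and $L=r_b$. Let $A$ be a smooth solution on $J=[L^2/2,t_1]$, where $t_1\ge L^2$. Put $\zeta_k=\sup_Jz_k+r_k$ and $\delta^2=\int_J\|u\|_2^2\,dt$. If $\sum_{k=a}^b\zeta_k\le\ep_1$, then
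\[
\sup_{[L^2,t_1]}h_i^2+\int_{L^2}^{t_1}\|u\|_{L^2(Z_i)}^2dt\le C\Theta\delta^2,\qquad \Theta=(\la/r_i)^2+(r_i/L)^{5/2}.
\]
\end{proposition}

\begin{proof}
Let $\zeta(s)=\zeta_k$ on $Z_k$. We will fix a large constant $C_1$, and then require $C_1\ep_1\le1$. Define
\[
m=C_1\zeta_k+\tfrac12\big(e^{a-k}+e^{k-b}\big)\ \text{ on }Z_k\ \ (a\le k<i),\qquad m=\tfrac94\ \text{ for }s\ge i .
\]
Define $\varphi(s)$ by $\dot\varphi=2-m$ and $\varphi(i)=2i$. Since $\int_a^im\,ds\le C$, the weight $e^{2\varphi}$ is comparable to $r^4$ for $a\le s\le i$. It equals $r_i^4(r_i/r)^{1/2}$ for $s\ge i$.

Let $\psi$ be the cutoff of the previous proof. Put $v=\psi e^\varphi u$ and $\mathcal N(t)=\|v(t)\|_2^2$, and apply \eqref{wen} with the function $\psi e^\varphi$. Each term on the right of \eqref{wen} is gauge invariant and conformally invariant. We may therefore compute it in the metric $r^{-2}\g$, and in the gauge of Lemma \ref{gauge} for the time in question. With all norms and integrals on the right taken in $\hat\g$, this gives
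\[
\tfrac12\mathcal N'\le-\int\big(|dv|^2-(2-m)^2|v_1|^2\big)+C\int\zeta\big(|v|^2+|\n v|^2\big)+C\mathcal E,
\]
where $\mathcal E=\int_{Z_a\cup Z_b}e^{2\varphi}|u|^2$.

Write $u=u_0\,ds+u_1$. The Euclidean divergence of $u$ is $r^{-2}(\dot u_0+2u_0+\dv_\Sigma u_1)$. Since $d_A^*u=0$, the expression in parentheses is bounded by $C\zeta(|u|+|\n u|)$. The function $\vartheta$ of Lemma \ref{hardy} is
\[
\vartheta=\psi e^\varphi(\dot u_0+2u_0+\dv_\Sigma u_1)+\dot\psi e^\varphi u_0 .
\]
Hence $|\vartheta|\le C\zeta(|v|+|\n v|)+C|\dot\psi|e^\varphi|u|$. We have $m\ge C_1\zeta$ everywhere, and $m\ge\frac12$ on $Z_a\cup Z_b$. If $C_1$ is large, Lemma \ref{hardy} therefore absorbs all terms containing $\zeta$.

Return now to the metric $\g$. The size of the weight on $Z_a$ and $Z_b$ gives $\mathcal E\le Cr_i^2\Theta\|u\|_2^2$. Thus
\begin{equation}\label{Nineq}
\mathcal N'+c\int_Mmr^{-2}|v|^2\le Cr_i^2\Theta\|u\|_2^2 .
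\end{equation}
Let $\eta(t)$ increase linearly from $0$ to $1$ on $[L^2/2,L^2]$, and equal $1$ afterwards. Since $m\ge cr/L$ on the support of $v$,
\[
2\eta\eta'\le\tfrac c2\eta^2mr^{-2}+CrL^{-3}
\]
there, with $c$ as in \eqref{Nineq}. Also $rL^{-3}e^{2\varphi}\le Cr_i^2(r_i/L)^{5/2}$ there. Hence
\[
(\eta^2\mathcal N)'+\tfrac c2\eta^2\int_Mmr^{-2}|v|^2\le Cr_i^2\Theta\|u\|_2^2 .
\]
Integrate in time. On $Z_i$ we have $m=9/4$, and $|v|^2$ is comparable to $r_i^4|u|^2$. The proposition follows.
\end{proof}

\section{Bounded curvature in finite time}\label{secB}

In this section we prove Theorem \ref{thmB}. Let $E=\|B(0)\|_2^2$, so that $\|B(t)\|_2^2\le E$ and $\int_0^T\|u\|_2^2\,dt\le E$. If $n\le3$, Lemma \ref{epsreg} applies with a fixed small $\rho$ and gives the theorem. So let $n=4$.

By \eqref{mom}, the measures $|B(t)|^2\,dV$ converge weakly to a measure $\mathfrak m$ as $t\uparrow T$. If $\mathfrak m$ has no atoms, then Lemma \ref{epsreg} again applies with a fixed small $\rho$, for all $t$ near $T$. We therefore suppose that $\mathfrak m(\{p\})=m_0>0$ for some $p\in M$, and derive a contradiction.

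\subsection{The scale of concentration}

Fix $\ep>0$, small in terms of $\ep_0$, $\ep_1$, $m_0$ and the constants $C$. Next fix $i_0$ so negative that the three numbers
\[
r_{i_0},\qquad \mathfrak m(\{0<r\le r_{i_0+3}\})^{1/2},\qquad \|u\|_{L^2([T-r_{i_0+2}^2,T)\times M)}
\]
are at most $\ep^2$. We consider only times $t\ge T-r_{i_0}^2$. Then $\sum_{k\le i_0+1}d_k(t)^2\le3\ep^4$. Moreover $d_k(t)\to0$ as $k\to-\infty$ and $t\to T$.

Call a pair $(a,t)$ \emph{quiet} if $z_k(t)\le\ep$ for $a-1\le k\le i_0+1$. In that case \eqref{ann} holds for $a\le k\le i_0$, and Proposition \ref{propB} gives, for $a\le i\le i_0$,
\begin{equation}\label{rough}
f_i\le C\ep\big((r_a/r_i)^{3/2}+(r_i/r_{i_0})^{3/2}\big)+C\sum_{k=a}^{i_0}e^{-\frac32|i-k|}(d_k+r_k^2).
\end{equation}
Together with \eqref{ann} this shows that
\begin{equation}\label{rough2}
z_i(t)\le C\ep(r_a/r_i)^{3/2}+o(1)\qquad\text{as }i\to-\infty,\ t\to T,
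\end{equation}
uniformly over quiet pairs $(a,t)$ with $a\le i$.

Let $\mathfrak a(t)$ be the largest $k\le i_0+1$ with $z_k(t)\ge\ep$. Such a $k$ exists for $t$ near $T$. Otherwise we could let $a\to-\infty$ in \eqref{rough}, square and sum, and obtain $\int_{r\le r_{i_0}}|B(t)|^2\le C\ep^2<m_0/2$. On the other hand, \eqref{ann} gives $\limsup_{t\to T}z_k(t)\le C\ep^2<\ep$ for each $k\le i_0+1$. Hence $\mathfrak a(t)\to-\infty$ as $t\to T$.

Fix a large integer $N$. The constants $c$ and $C$ will not depend on it. For large $j$ put
\[
t_j=\sup\{t<T:\ \mathfrak a(t)\ge-jN-1\}.
\]
Then $t_j\le t_{j+1}<T$ and $t_j\to T$. By continuity, $(-jN,t)$ is quiet for all $t\ge t_j$, while $i_j:=\mathfrak a(t_j)\ge-jN-1$. Since $z_{i_j}(t_j)\ge\ep$, the bound \eqref{rough2} shows that $i_j\le-jN+C$.

Suppressing $j$, write
\[
a=-jN,\quad \la=r_a,\quad \ell=|a|,\quad \tau=t_{j+1}-t_j,\quad \delta^2=\int_{t_j}^{t_{j+1}}\|u\|_2^2\,dt .
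\]
The sum of $\delta^2+\tau$ over $j$ is finite, and the sum of $1/\ell$ is not. So along a subsequence there are positive numbers $\gamma\to0$ with
\begin{equation}\label{cheap}
\ell(\delta^2+\tau)\le\gamma^2 .
\end{equation}
From now on $j$ is large and $o(1)$ refers to this subsequence. We translate time so that $t_j=0$. Thus $(a,t)$ is quiet for $0\le t\le\tau$, and $(a-N,\tau)$ is quiet.

Let $b_0$ be the least integer with $r_{b_0}^2\ge\la^2/\gamma$, and put $t_*=r_{b_0}^2$.

\begin{lemma}\label{lower}
If $N$ is large, then $\tau>t_*$ and $\int_{c\la\le r\le C\la}|B(t_*)|^2\ge c\ep^2$.
\end{lemma}

\begin{proof}
Since $z_{i_j}(0)\ge\ep$ and $d_{i_j}(0)=o(1)$, \eqref{ann} shows that $\|B(0)\|_{L^2(Z_{i_j}^*)}\ge c\ep$. Let $Y=Z_{i_j-2}\cup\dots\cup Z_{i_j+2}$. We have $(1+t_*^{1/2}/\la)\delta\le C\gamma^{1/2}$. So \eqref{slow} gives $\|B(t)\|_{L^2(Y)}\ge c\ep$ for $0\le t\le\min(\tau,t_*)$. But \eqref{rough2}, applied to the pair $(a-N,\tau)$, gives $\|B(\tau)\|_{L^2(Y)}\le C\ep e^{-3N/2}+o(1)$. Hence $\tau>t_*$ when $N$ is large.
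\end{proof}

\subsection{Decay estimates on geometric time intervals}

Cover $[t_*,\tau]$ by the intervals $I_b=[r_b^2,\min(r_{b+1}^2,\tau)]$, where $b\ge b_0$ and $r_b^2\le\tau$. There are at most $\ell$ of them. For a given $b$ write $L=r_b$, and let $\delta_b^2$ be the integral of $\|u\|_2^2$ over $[L^2/4,\max I_b]$. Define
\[
\kappa(t)=\frac\gamma\ell+\Big(\frac{\la^2}t\Big)^{1/18}+(\ell t)^{1/2},\qquad \kappa_b=\kappa(L^2),\qquad \eta_b=\kappa_b+\frac{\ell\delta_b^2}\gamma .
\]
On $I_b$ the function $\kappa$ is comparable to $\kappa_b$. By \eqref{cheap}, and since $\sum_b\delta_b^2\le2\delta^2$,
\begin{equation}\label{sums}
\sum_b\eta_b\le C\gamma^{1/18},\qquad \ell\delta_b^2+\delta_b^2/\kappa_b\le2\eta_b,\qquad L+\ell L^2\le2\kappa_b .
\end{equation}

\begin{lemma}\label{decay}
For $a\le i\le b$,
\begin{align}
\int_{I_b}\|u\|_{L^2(Z_i)}^2\,dt&\le C\delta_b^2\big((\la/r_i)^2+(r_i/L)^{5/2}\big),\label{d1}\\
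\|f_i\|_{L^2(I_b)}&\le C\big(L\la^2r_i^{-2}+\la\delta_b+r_i^2L^{-1}(\delta_b+\kappa_b)\big).\label{d2}
\end{align}
If $\tau\in I_b$, then for $a-N\le i\le b$,
\begin{equation}\label{d3}
f_i(\tau)\le C\big((e^{-N}\la/r_i)^{3/2}+\delta\la/r_i+(r_i/L)^{5/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $J=[L^2/2,\max I_b]$, and let $D_k$ be the $L^2$ norm of $u$ over $[L^2/4,\max I_b]\times Z_k^*$. For $t\in J$ and $a\le k\le b$ we have $d_k(t)\le D_k$. The Schwarz inequality gives $\sum_{k=a}^bD_k\le C\ell^{1/2}\delta\le C\gamma$.

Apply \eqref{Best} on $[a,b]$ with $\mu=3/2$ and $h_k\le CD_k$. Then apply \eqref{ann} and sum. We obtain
\[
\sum_{k=a}^b\big(\sup_Jz_k+r_k\big)\le C(\ep+\gamma+L)\le\ep_1 .
\]
So Proposition \ref{propu} applies, and so does Proposition \ref{propB} with $\mu=2$. The former gives \eqref{d1}, the cases $i=a,b$ being trivial.

To estimate $z_b$, apply \eqref{Best} on $[a,i_0]$ with $\mu=3/2$, this time using $h_k\le r_k\|u(t)\|_2$. For $|i-b|\le1$ and $t\in I_b$ we find
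\[
f_i(t)\le C\big((\la/L)^{3/2}+(L/r_{i_0})^{3/2}+L\|u(t)\|_2\big)\le C\big(\kappa_b+L\|u(t)\|_2\big).
\]
By \eqref{ann}, it follows that $\|z_b\|_{L^2(I_b)}\le CL(\kappa_b+\delta_b)$.

Now take the $L^2(I_b)$ norm in \eqref{Best} on $[a,b]$, with $\mu=2$. By \eqref{d1}, $\|h_k\|_{L^2(I_b)}\le C\delta_b(\la+r_k^{9/4}L^{-5/4})$. These terms contribute at most $C\delta_b(\la+r_i^2L^{-1})$. The terms $r_k^2$ contribute at most $CL\ell r_i^2\le Cr_i^2L^{-1}\kappa_b$. This proves \eqref{d2}.

Finally, $h_k(\tau)\le C\delta(\la/r_k+(r_k/L)^{5/4})$ for $a-N\le k\le b$. For $a<k<b$ this is Proposition \ref{propu}. For the other $k$ it follows from $h_k\le Cd_k\le C\delta$. Insert this in \eqref{Best} on $[a-N,b]$, with $\mu=3/2$, to obtain \eqref{d3}.
\end{proof}

\subsection{The second moment}

On $[t_*,\tau]$ define
\[
R(t)=\big(\la^2t/\kappa(t)\big)^{1/4},\qquad \beta=\gamma^{1/4}\la .
\]
We have $|R'|\le CR/t$. Since $(\la^2/t)^{1/18}\le\kappa\le1$, both $\la/R$ and $R^2/t$ are $o(1)$. Since $\kappa\ge t^{1/2}$, we also have $R^2\le\la t^{1/4}=o(\beta)$.

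Extend $M$ slightly beyond its boundary, and let $y$ be \emph{Riemannian normal} coordinates at $p$. If $p\in\p M$, choose them so that $\p/\p y^4=-\nu$ at $p$. Then $|y|=r(1+O(r))$ and
\[
\n^2|y|^2=2\g+O(r^2),\qquad \n^2y^4=O(r).
\]
On $\p M$ we have
\[
y^4=O(r^2),\qquad \n y^4=-\nu+O(r),\qquad \p_\nu|y|^2=O(r^2).
\]
Let $\varsigma=0$ if $p$ is interior. Otherwise let $\varsigma=-1$ in case (M) and $\varsigma=1$ in case (D). Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\phi=\chi(r/R(t))\big(|y|^2+\varsigma\beta y^4\big),\qquad V(t)=\int_M\phi e .
\]
Then $|\phi|\le C(r^2+\beta^2)$ and $\phi\ge\chi\cdot(r^2/4-C\beta^2)$. By Lemma \ref{lower},
\begin{equation}\label{Vlow}
V(t_*)\ge c\ep^2\la^2-o(\la^2).
\end{equation}

\begin{lemma}\label{Vlem}
$V(\tau)\ge V(t_*)-o(\la^2)$.
\end{lemma}

\begin{proof}
We use \eqref{mom}, adding the term $\int\p_t\phi\,e$. Where $r\le R$ we have $\p_t\phi=0$. Since $S$ is trace free, we also have $|\langle S,\n^2\phi\rangle|\le C(r^2+\beta^2)|B|^2$ there. Where $R\le r\le2R$ we have $|\n^2\phi|+|\p_t\phi|\le C$.

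Consider the boundary term, for $p\in\p M$. Since $\p_\nu r=0$ and $R^2=o(\beta)$,
\[
\tfrac12\beta\chi\le-\varsigma\,\p_\nu\phi\le2\beta\chi\qquad\text{on }\p M,
\]
and the tangential gradient of $\phi$ is $O(r)$. For $X$ tangent to $\p M$,
\[
S(\nu,\nu)=\tfrac12\big(|B_{norm}|^2-|B_{tan}|^2\big),\qquad |S(\nu,X)|\le|B_{norm}|\,|B_{tan}|\,|X| .
\]
In case (M) it follows that $-S(\nu,\n\phi)=e\,\p_\nu\phi\ge0$. In case (D), $|B_{tan}|\le C$, and so for $r\le2R$
\[
-S(\nu,\n\phi)\ge\tfrac12\beta\chi e-C\beta-Cr|B| .
\]
Where $r\le\la$ we have $\chi=1$ and $Cr|B|\le\frac12\beta e+C\la^2/\beta$. The constant terms contribute at most $C(\beta R^3+\la^5/\beta)$ to the boundary integral. This is at most $C\la^2$, because $\la^2\le\gamma\tau$. In all cases, therefore,
\begin{align*}
-V'\le{}&C\int_{r\le2R}(r^2+\beta^2)|u|^2+C\int_{R\le r\le2R}|B|^2+C\int_{r\le2R}(r^2+\beta^2)|B|^2\\
&+C\int_{\p M\cap\{\la\le r\le2R\}}r|B|+C\la^2 .
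\end{align*}

Let $T_1,\dots,T_4$ be the integrals over $I_b$ of the four integrals on the right. On $I_b$, $R$ is comparable to $R_b=R(L^2)$, and $R_b^4=\la^2L^2/\kappa_b$. The region $r\le\la$ contributes at most $C\la^2\delta_b^2$ to $T_1$ and $CE\la^2L^2$ to $T_3$. On the remaining annuli $Z_i$, which satisfy $\la\le r_i\le CR_b$, we use \eqref{d1} and \eqref{d2}. With \eqref{sums} we obtain
\begin{align*}
T_1&\le C\delta_b^2\big(\ell\la^2+R_b^4L^{-2}\big)\le C\la^2\eta_b,\\
T_2&\le C\big(L^2\la^4R_b^{-4}+\la^2\delta_b^2+R_b^4L^{-2}(\delta_b^2+\kappa_b^2)\big)\le C\la^2\eta_b,\\
T_3&\le C\big((1+E)\la^2L^2+R_b^2\la^2\eta_b\big)\le C(1+E)\la^2\eta_b,\\
T_4&\le C\sum_ir_i^2L\|f_i\|_{L^2(I_b)}\le C\big(\ell L^2\la^2+R_b^2L\la+R_b^4\big)\le C\la^2\eta_b .
\end{align*}
In the last line we used $R_b^2\le C\la$ and $R_b^4\le C\la^2L$. Also $\la^2|I_b|\le C\la^2\eta_b$. Sum over $b$, and recall that $\sum_b\eta_b=o(1)$.
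\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\tau\in I_b$. We estimate $V(\tau)$ by the total energy where $r\le e^{-N}\la$, and by \eqref{d3} elsewhere:
\[
V(\tau)\le C\Big((1+E)e^{-2N}\la^2+E\beta^2+(\ell+N)\delta^2\la^2+R_b^2(R_b/L)^{5/2}\Big).
\]
The second and third terms are $o(\la^2)$. So is the last, since it equals
\[
\la^2\kappa_b^{-9/8}(\la^2/L^2)^{1/8}\le\la^2(\la^2/L^2)^{1/16}\le\la^2\gamma^{1/16}.
\]
With \eqref{Vlow} and Lemma \ref{Vlem} this gives $c\ep^2\le C(1+E)e^{-2N}+o(1)$. For $N$ large this is a contradiction.
\end{proof}

\section{Short time existence and uniqueness}

In this section either $\sigma=1$ and $n\le4$, or $\sigma=1/2$ and $n=3$.

\subsection{The parabolic equation}

Let $-\Delta=d_{\bar A}^*d_{\bar A}+d_{\bar A}d_{\bar A}^*$ be the self-adjoint Laplacian on 1-forms whose domain consists of the $\w\in W_2$ with
\[
\text{(M)}\quad \w_{norm}=0,\ (d_{\bar A}\w)_{norm}=0,\qquad\quad \text{(D)}\quad \w_{tan}=0,\ d_{\bar A}^*\w|_{\p M}=0 .
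\]
Let $H_s$ be the scale of spaces with norms $\|(1-\Delta)^{s/2}\w\|_2$. For $s=1$ and $s=1/2$ these are the spaces defined earlier. For $0\le s\le2$, interpolation gives $H_s\subset W^{s,2}$.

For a connection $\hat A=\bar A+\w$ with curvature $\hat B$, consider the equation
\begin{equation}\label{par}
\w'=-d_{\hat A}^*\hat B-d_{\hat A}d_{\bar A}^*\w=\Delta\w+X(\w).
\end{equation}
Here $X(\w)$ is a sum of terms of the types $1$, $\w$, $\w\cdot\n\w$ and $\w^3$, with smooth coefficients.

\begin{proposition}\label{proppar}
For $\w_0\in H_\sigma$ there are $T>0$ and a continuous map $\w:[0,T]\to H_\sigma$ with $\w(0)=\w_0$ that is smooth on $(0,T]\times M$ and satisfies \eqref{par} and the boundary conditions of $\Delta$ there. Moreover $\int_0^Tt^{-1/2}\|\w\|_{H_{\sigma+1/2}}^2dt<\infty$. The time $T$ can be chosen uniformly on compact subsets of $H_\sigma$.
\end{proposition}

\begin{proof}
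For $\sigma=1$ we have $H_1\subset L^4$ and $H_{3/2}\subset L^8\cap W^{1,8/3}$. For $\sigma=1/2$ we have $H_{1/2}\subset L^3$, $H_1\subset L^6$ and $L^{3/2}\subset H_{-1/2}$. H\"older's inequality gives in both cases
\[
\|X(\w)\|_{H_{\sigma-1}}\le C(1+\|\w\|_{H_\sigma})\big(1+\|\w\|_{H_{\sigma+1/2}}^2\big),
\]
with the corresponding bound for differences.

Put $\beta_\w(t)=t^{1/4}\|\w(t)\|_{H_{\sigma+1/2}}$, and let $[\w]$ be the sum of the norms of $\beta_\w$ in $L^\infty(0,T)$ and $L^2((0,T),dt/t)$. Consider the set of continuous paths in $H_\sigma$ with
\[
\sup_t\|\w\|_{H_\sigma}\le\|\w_0\|_{H_\sigma}+1,\qquad \beta_\w(0+)=0,\qquad [\w]\le\eta,
\]
metrized by the norm $\sup_t\|\w\|_{H_\sigma}+[\w]$. For $t\le1$ the operator $e^{t\Delta}$ maps $H_{\sigma-1}$ to $H_\sigma$ and to $H_{\sigma+1/2}$, with norms at most $Ct^{-1/2}$ and $Ct^{-3/4}$. The map
\[
\beta\mapsto t^{1/4}\int_0^t(t-s)^{-3/4}s^{-1/2}\beta(s)\,ds
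\]
is a multiplicative convolution with an integrable kernel. It is thus bounded on $L^\infty$ and on $L^2(dt/t)$.

It follows that on our set $\int_0^te^{(t-s)\Delta}X(\w(s))\,ds$ has norm at most $C'(T^{1/2}+\eta^2)$ and Lipschitz constant at most $C'(T^{1/4}+\eta)$, where $C'$ depends on $\|\w_0\|_{H_\sigma}$. By the spectral theorem, $[e^{t\Delta}\w_0]\le C\|\w_0\|_{H_\sigma}$. By density, $[e^{t\Delta}\w_0]$ tends to zero with $T$, uniformly on compact sets. Choose $\eta$ small and then $T$ small. The contraction principle solves the integral form of \eqref{par}.

For $t>0$ the integral equation bounds $\w$ locally in $H_s$ for all $s<\sigma+1$. If $\sigma=1/2$, this puts $X(\w)$ in $L^2$, and so we again reach all $s<2$. Thus $X(\w)$ is locally bounded in $L^q$ for every $q<4$. The parabolic $L^q$ estimates \cite{So}, with $q=7/2$ and then $q=8$, show that $\n\w$ is H\"older continuous. The Schauder estimates then give smoothness.
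\end{proof}

\subsection{Recovery of the Yang-Mills solution}

\begin{lemma}\label{action}
Let $n=3$, and let $A$ be a smooth solution with $\int_0^Tt^{-1/2}\|B\|_2^2\,dt<\infty$. Then $t\|B(t)\|_\infty\to0$ as $t\downarrow0$, and
\begin{equation}\label{act}
\int_0^T\big(t^{1/2}\|u\|_2^2+t^{3/2}\|\n^Au\|_2^2\big)dt<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|B\|_2$ is non-increasing, $t^{1/2}\|B(t)\|_2^2\to0$. Lemma \ref{epsreg} with $\rho^2=t/2$ gives the first assertion. Integrating $\frac d{dt}\|B\|_2^2=-2\|u\|_2^2$ against $t^{1/2}$ bounds the first term in \eqref{act}.

By \eqref{wen}, $\frac d{dt}\|u\|_2^2+2\|d_Au\|_2^2=O(t^{-1})\|u\|_2^2$. Integrating against $t^{3/2}$ shows that $\int t^{3/2}\|d_Au\|_2^2\,dt<\infty$. Finally, the gauge invariant Gaffney-Friedrichs inequality \cite[Section 4]{CG} and $d_A^*u=0$ give $\|\n^Au\|_2^2\le C\|d_Au\|_2^2+C(1+\|B\|_\infty)\|u\|_2^2$.
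\end{proof}

\begin{proposition}\label{short}
Let $A_0=\bar A+\w_0$, with $\w_0$ and $T$ as in Proposition \ref{proppar}. There are a smooth solution $\tilde A$ on $(0,T]$, with $\tilde A(t)-\bar A\in H_1$, and a gauge function $k$, equal to $I$ on $\p M$ in case {\rm(D)}, such that $A=\tilde A^k$ has the following properties. The map $A-\bar A$ extends continuously to $[0,T]$ with values in $H_\sigma$, and $A(0)=A_0$. If $\sigma=1$, then $k\in W_2$, $t^{n/4}\|B(t)\|_\infty\to0$, and $A$ is a strong solution. If $\sigma=1/2$, then $k\in W^{1,3}$ and $\tilde A$ has finite action.
\end{proposition}

\begin{proof}
On $(0,T]$ solve $g'g^{-1}=d_{\bar A}^*\w$ with $g(T)=I$, and put $\tilde A=\hat A^g$. Then
\[
\tilde A'=g^{-1}\big(\w'+d_{\hat A}d_{\bar A}^*\w\big)g=-d_{\tilde A}^*\tilde B .
\]
In case (M) the boundary conditions give $\hat B_{norm}=0$. In case (D) they give $g=I$ on $\p M$. So $\tilde A$ is a smooth solution. Write $\tilde\w=\tilde A-\bar A$ and $u=\tilde A'$. Since $\tilde\w(T)=\w(T)$ and $u(t)\in H_1$, we have $\tilde\w(t)\in H_1$. Note that
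\begin{equation}\label{dg}
d_{\bar A}g=g\tilde\w-\w g .
\end{equation}

\emph{The case $\sigma=1$.} Here $|\tilde B(t)|=|\hat B(t)|$ converges in $L^2$ as $t\downarrow0$. Hence $\int_0^T\|u\|_2^2\,dt<\infty$, and in Lemma \ref{epsreg} with $\rho^2=t/2$ the number $\mathsf e+\mathsf d$ tends to zero, uniformly in $x$. So $t^{n/4}\|\tilde B(t)\|_\infty\to0$, and for $t$ below some $t_1>0$,
\[
\|u(t)\|_\infty^2\le Ct^{-3}\int_{t/2}^t\|u\|_2^2\,ds .
\]
Let $G(x)=\int_0^{t_1}|u(t,x)|\,dt$. By the Schwarz and Hardy inequalities,
\begin{align*}
\|G^2\|_2&\le2\int_0^{t_1}\|u(t)\|_\infty\int_0^t\|u(s)\|_2\,ds\,dt\\
&\le4\Big(\int_0^{t_1}t^2\|u\|_\infty^2\,dt\Big)^{1/2}\Big(\int_0^{t_1}\|u\|_2^2\,dt\Big)^{1/2}\le C\int_0^{t_1}\|u\|_2^2\,dt .
\end{align*}
Thus $G\in L^4$, and $\tilde A(t)$ converges in $L^4$ to some $\tilde A_0$. Since $d_{\bar A}^*u=-[\tilde\w\lrc u]$,
\[
\int_0^{t_1}|d_{\bar A}^*u|\,dt\le C\big(|\tilde\w(t_1)|+G\big)G\in L^2 .
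\]
So $d_{\bar A}^*\tilde\w(t)$ converges in $L^2$.

By \eqref{dg}, $g(t)$ is bounded in $W^{1,4}$. Every sequence of times tending to $0$ thus has a subsequence along which $g$ converges, weakly and almost everywhere, to a gauge function $g_0$ with $\tilde A_0=A_0^{g_0}$. Along it $\tilde B=g^{-1}\hat Bg$ converges in $L^2$, necessarily to the curvature of $\tilde A_0$. Hence $\tilde B(t)$ converges in $L^2$ as $t\downarrow0$, and so does $d_{\bar A}\tilde\w(t)$. By the Gaffney-Friedrichs inequality, $\tilde\w(t)$ converges in $H_1$.

Fix one limit $g_0$. It satisfies \eqref{dg} at $t=0$, so $g_0\in W_2$. In case (D) it equals $I$ on $\p M$. Take $k=g_0^{-1}$. Then
\begin{equation}\label{conj}
A(t)-A_0=g_0\big(\tilde A(t)-\tilde A_0\big)g_0^{-1}.
\end{equation}
Conjugation by $g_0$ is bounded on $H_1$, and all the assertions follow.

\emph{The case $\sigma=1/2$.} We have $\|\hat B\|_2\le C(1+\|\w\|_3)(1+\|\w\|_{H_1})$. So $\tilde A$ has finite action and \eqref{act} holds. We use the $J$-method of real interpolation \cite{BL} in the following form: if
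\[
\int_0^T\big(t^{1/2}\|u\|_{X_0}^2+t^{3/2}\|u\|_{X_1}^2\big)dt<\infty,
\]
then $\int_0^Tu\,dt$ converges in $(X_0,X_1)_{1/2,2}$.

By the Kato and Sobolev inequalities, $\|u\|_6\le C(\|\n^{\tilde A}u\|_2+\|u\|_2)$. So we may take $(X_0,X_1)=(L^2,L^6)$, and $\tilde\w$ is bounded in $L^3$. Then
\[
\|u\|_{H_1}\le C\big(\|\n^{\tilde A}u\|_2+\|u\|_2+\|\tilde\w\|_3\|u\|_6\big).
\]
So we may also take $(X_0,X_1)=(L^2,H_1)$, and $\tilde\w(t)$ converges in $H_{1/2}$.

As before, \eqref{dg} yields $g_0\in W^{1,3}$ with $\tilde A_0=A_0^{g_0}$, and we take $k=g_0^{-1}$. Conjugation by $g_0$ is bounded on $L^2$ and on $H_1$, hence on $H_{1/2}$. Now \eqref{conj} completes the proof.
\end{proof}

\subsection{Uniqueness of solutions}

\begin{proposition}\label{unique}
Two strong solutions with the same initial value and the same boundary condition coincide. The same holds for two solutions of finite action with the same $L^2$ limit at $t=0$.
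\end{proposition}

\begin{proof}
Let $\alpha=A_1-A_2$ and $y=\|\alpha\|_2^2$. We have
\[
d_{A_1}\alpha=B_1-B_2+\tfrac12[\alpha\wedge\alpha],\qquad d_{A_2}\alpha=B_1-B_2-\tfrac12[\alpha\wedge\alpha].
\]
For strong solutions we may integrate by parts, because either $(B_j)_{norm}=0$ or $\alpha_{tan}=0$. This gives the identity of \cite{CG},
\[
y'=-2\|B_1-B_2\|_2^2-(B_1+B_2,[\alpha\wedge\alpha]).
\]
Hence for $0<s<t$,
\begin{equation}\label{gron}
y(t)\le y(s)\exp\Big(C\int_s^t\big(\|B_1\|_\infty+\|B_2\|_\infty\big)\Big).
\end{equation}

For solutions $\tilde A_j^{k_j}$ of finite action, \eqref{gron} holds if the $k_j$ are smooth. It then holds in general, because in three dimensions smooth gauge functions are dense in $W^{1,3}$. This is the mollification argument of \cite{SU}. In case (D) one first extends $k_j$ by $I$ and pushes it inward, so as to preserve the boundary value.

In both settings $t\|B_j(t)\|_\infty\to0$. So \eqref{gron} gives $y(t)\le y(s)(t/s)^{1/4}$ for small $t$. For strong solutions,
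\[
\tfrac12\tfrac d{dt}\|A_j-A_0\|_2^2=-(B_j,d_{A_j}(A_j-A_0))
\]
is bounded near $0$, so $y(s)=O(s)$. For solutions of finite action, \eqref{act} gives $\int_0^s\|u_j\|_2\,dt=O(s^{1/4})$, so $y(s)=O(s^{1/2})$. Letting $s\downarrow0$, we find $y(t)=0$ for small $t$. By \eqref{gron}, $y(t)=0$ for all $t$.
\end{proof}

\section{Long time existence}\label{secL}

\subsection{Dimensions at most four}

\begin{proof}[Proof of Theorems \ref{thmM}, \ref{thmD}, \ref{thmR} and \ref{thmH}]
Uniqueness is Proposition \ref{unique}.

In Theorem \ref{thmM} we may assume that $A_0-\bar A\in H_1$. Indeed, by the trace theorem there is a section $\xi\in W_2$ of the adjoint bundle with $\xi=0$ and $\n_\nu\xi=-(A_0-\bar A)(\nu)$ on $\p M$. The derivatives of $\exp$ are bounded on the Lie algebra of $K$, and $\n\xi\in L^4$. So $g=\exp\xi$ is in $W_2$, and $A_0^g-\bar A\in H_1$. Gauge functions in $W_2$ form a group. They preserve strong solutions, condition (M), and the condition $(A(t)-A_0)_{norm}=0$.

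Thus Proposition \ref{short} applies in every case. It remains to show that $\tilde A$ extends to a smooth solution on $(0,\infty)$, for then $\tilde A^k$ has all the asserted properties.

Suppose that its maximal interval is $(0,T^*)$ with $T^*<\infty$. By Theorem \ref{thmB}, $\tilde B$ is bounded near $T^*$. By Lemma \ref{epsreg}, so is $u$. Then \eqref{wen} with $\psi=1$ shows that $\tilde B'=d_{\tilde A}u$ is square integrable near $T^*$. Hence, as $t\uparrow T^*$, the forms $\tilde\w$ and $d_{\bar A}^*\tilde\w$ converge uniformly and $\tilde B$ converges in $L^2$. So $\tilde\w(t)$ converges in $H_1$.

The existence time in Proposition \ref{short} is uniform on compact subsets of $H_1$. Starting from $\tilde A(t_0)$, with $t_0$ close to $T^*$, we therefore obtain a strong solution $\tilde A_1^{k_1}$ that exists beyond $T^*$, with $\tilde A_1$ smooth for $t>t_0$. By uniqueness it equals $\tilde A$ on $(t_0,T^*)$. At any time in this interval,
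\[
d_{\bar A}k_1=k_1(\tilde A-\bar A)-(\tilde A_1-\bar A)k_1 .
\]
The coefficients are smooth, so $k_1$ is smooth. Thus $\tilde A_1^{k_1}$ is a smooth extension of $\tilde A$ beyond $T^*$, a contradiction.
\end{proof}

\subsection{Dimensions five and higher}

We localize Grotowski's comparison argument \cite{Gro}, using a subsolution shaped like the self-similar solutions in \cite{We}.

\begin{proof}[Proof of Theorem \ref{thm5}]
Let $r=|x|$ and $A^{ij}=w(t,r)(x^idx^j-x^jdx^i)$. Then $A_{norm}=0$, and \eqref{ymh} reduces to the radial semilinear heat equation
\[
w_t=w_{rr}+\frac{n+1}rw_r+3(n-2)w^2-(n-2)r^2w^3
\]
on the unit ball of $\R^{n+2}$. Conditions (D) and (M) become $w=0$ and $w_r+2w=0$ at $r=1$. Smooth radial data that vanish near $r=1$ give a smooth solution, which continues as long as it is bounded, and the comparison principle holds. Since $|B|\ge c|(r^2w)_r|/r$, we have $\sup|w|\le C\sup|B|$. So it suffices to make $w$ blow up.

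Choose such data $w_0^*$ with $w_0^*(1/2)=8$. Its solution satisfies $w^*(t,1/2)\ge20/3$ on some interval $[0,T_1]$. Put
\[
\underline w=\frac5{3Q},\qquad Q=r^2+\tfrac12(T_1-t),\qquad q=r^2/Q\in[0,1].
\]
Substitution shows that $\underline w$ is a subsolution provided that
\[
\tfrac12\le(1-q)(3n-14)+\tfrac29q(n-2),
\]
and this holds for $n\ge5$.

Take data $w_0\ge w_0^*$ with $w_0\ge\underline w(0,\cdot)$ on $[0,1/2]$. For $t<T_1$, as long as $w$ exists, we have $w\ge w^*\ge\underline w$ at $r=1/2$. Hence $w\ge\underline w$ on $[0,1/2]$. Since $\underline w(t,0)\to\infty$ as $t\uparrow T_1$, the solution $w$ blows up no later than $T_1$.
\end{proof}

\end{document}
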